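\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\cohom}{H}
\newcommand{\A}{\mathcal A}
\newcommand{\m}{\mathfrak m}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The local lifting problem modulo $p$}
\author{Claude}
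\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite group action on $k[[z]]$ lifts to characteristic zero if and only if it has a deformation of finite order in characteristic $p$ with suitable multipliers at its fixed points, provided that $p$ is large compared with the $p$-class of the wild inertia group. For abelian wild inertia of any order and conductor, $p\geq11$ suffices. The proof rests on a realization theorem for all finite groups and all primes. Automorphisms of the $p$-adic disc that permute their fixed points, have roots of unity as multipliers, and satisfy the group relations beyond $(\zeta_p-1)^3$ can be corrected to an action.
\end{abstract}

\maketitle

\begingroup
\small
\tableofcontents
\endgroup

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. A finite group action on a smooth projective curve over $k$ lifts to characteristic zero exactly when the actions of its inertia groups on the completed local rings do \cite{GM98,BM}. For a complete local ring $S$ with residue field $k$, let $\A(S)$ be the group, under composition, of series $\varphi\in S[[z]]$ with $\varphi(0)\in\m_S$ and $\varphi'(0)\in S^\times$. A \emph{local action} of a finite group $G$ is an injective homomorphism $\bar\rho:G\to\A(k)$. It forces $G=P\rtimes\Z/m$, where $P$ is a $p$-group and $p\nmid m$. A \emph{deformation} is a homomorphism $G\to\A(S)$ reducing to $\bar\rho$, and a \emph{lift} is a deformation over a finite extension of $W(k)$. Tame actions always lift, so we assume $P\neq1$.

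Lifts exist for cyclic $G$, by Sekiguchi--Oort--Suwa \cite{SOS}, Green--Matignon \cite{GM98}, Obus--Wewers \cite{OW} and Pop \cite{Pop}. Kalita--Ray \cite{KR} and Hayashi \cite{Hay} have recently treated dihedral groups of order $2p^n$ for odd $p$, and \cite{KR} also treats lifting in towers for metacyclic groups. For noncyclic $P$, the literature provides lifts for particular groups and families, and a sequence of necessary conditions \cite{Ber,CGH,BW,Pag}; see \cite{Obus} for a survey.

The finest of these conditions come from \emph{Hurwitz trees}, which record the distances between the fixed points of a lift and the leading terms of the action near them. Henrio \cite{Hen} showed that Hurwitz trees for $\Z/p$ are realized by lifts. Brewis--Wewers \cite{BW} defined trees for arbitrary groups. Dang \cite{Dang} constructed differential Hurwitz trees for all cyclic towers and left their realization open. This suggests the following question.

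\begin{question}\label{question}
Is there a refinement of the Hurwitz tree, of finite order and in characteristic $p$, whose existence is equivalent to the existence of a lift?
\end{question}

Our answer uses the following notion. We write $\Sigma^\sigma$ for a fixed set and $P_b$ for a stabilizer. The derivative of an automorphism at a fixed point is its \emph{multiplier}.

\begin{definition}\label{defmarked}
Let $\mu\subset S^\times$ be a finite cyclic group. A \emph{marked deformation with multipliers in $\mu$} consists of a deformation $\rho:G\to\A(S)$, a finite $G$-set $\Sigma$, and elements $z_b\in\m_S$, for $b\in\Sigma$, with $\rho(\sigma)(z_b)=z_{\sigma b}$, such that:
\begin{enumerate}[label=\textup{(M\arabic*)}]
\item\label{M1} for $1\neq\sigma\in P$, the series $\rho(\sigma)(z)-z$ is a unit times $\prod_{b\in\Sigma^\sigma}(z-z_b)$;
\item\label{M2} for $b\in\Sigma$, the map $\sigma\mapsto\rho(\sigma)'(z_b)$ embeds $P_b$ in $\mu$.
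\end{enumerate}
\end{definition}

Let $p^e$ be the exponent of $P$, and let $\Omega\subseteq P$ be generated by the elements of order $p$. Put $\Omega^{(0)}=\Omega$ and $\Omega^{(i+1)}=(\Omega^{(i)})^p[\Omega^{(i)},\Omega]$. The \emph{$p$-class} of $\Omega$ is the least $\ell$ with $\Omega^{(\ell)}=1$. Thus $\ell=1$ whenever the elements of order $p$ commute, and in particular when $P$ is abelian.

\begin{theorem}\label{theoremmain}
Suppose $p\geq4\ell+7$. The following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The action $\bar\rho$ lifts to characteristic zero.
\item For some $q\in1+tk[[t]]$ with $q\neq1$, it has a marked deformation over $k[[t]]/(\Phi_{p^e}(q))$ with multipliers in $\langle q\rangle$. Here $\Phi_{p^e}$ is the cyclotomic polynomial.
\item It has a deformation over $R/p^{e+1}$ for some finite extension $R$ of $W(k)$.
\end{enumerate}
\end{theorem}

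The ring in (b) is an Artinian $k$-algebra, so this answers Question \ref{question} in the stated range. There is no restriction on the conductor of $\bar\rho$ or on the ramification of $R$.

\begin{corollary}\label{corglobal}
Let a finite group $\Gamma$ act faithfully on a smooth projective connected curve over $k$ of genus $g$. Suppose that $p\geq11$, and that either the wild inertia groups are abelian or $2\leq g\leq p^{(p-7)/8}$. Then the action lifts to characteristic zero if and only if each of its wild local actions satisfies \textup{(b)}.
\end{corollary}

For the other odd primes, the same criterion holds at a different precision. Let $R$ be a finite extension of $W(k)[\zeta_p]$, with $v(p)=1$, and put $\m_c=\{y\in R:v(y)\geq c\}$.

\begin{theorem}\label{theoremtruncated}
Let $p$ be odd and $c\geq(4\ell+4)/(p-2)$. If $\bar\rho$ has a marked deformation over $R/\m_c$ with multipliers in the group of roots of unity of $R$, then $\bar\rho$ lifts over $R$.
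\end{theorem}

Both theorems follow from a realization theorem with no hypothesis on $G$ or $p$. Put $i(\sigma)=\ord_z(\bar\rho(\sigma)(z)-z)$. This is the number of fixed points, with multiplicity, of any lift of $\bar\rho(\sigma)$ in the open unit disc.

\begin{theorem}\label{theoremrealization}
Let $\Sigma\subset\m_R$ be a finite set with an action of $G$. For each $\sigma\in G$, let $\rho(\sigma)\in\A(R)$ reduce to $\bar\rho(\sigma)$ and induce $\sigma$ on $\Sigma$. Suppose that, for $1\neq\sigma\in P$, the series $\rho(\sigma)$ has $i(\sigma)$ fixed points in $\Sigma$, with roots of unity as multipliers. If
\[
\rho(\sigma)\rho(\tau)\equiv\rho(\sigma\tau)\pmod{\m_c}\qquad(\sigma,\tau\in G)
\]
for some $c>3/(p-1)$, then $\bar\rho$ has a lift over $R$ with the same action on $\Sigma$ and the same multipliers for $P$. This lift is congruent to $\rho$ modulo $\m_{c-1/(p-1)}$.
\end{theorem}

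For $p\geq5$, the relations therefore need only hold modulo $p$. For cyclic $p$-groups no congruence is needed (Proposition \ref{propcyclic}).

\begin{remark}
Maranda's averaging argument \cite{Mar} corrects an approximate homomorphism whose error is divisible by $|P|^2\m_R$; see \cite{FF} for the general theory of such ultrametric stability. That threshold grows with $|P|$, and it never reaches a ring of characteristic $p$. We replace averaging by the integral Hodge--Tate estimate of Faltings \cite{Fal} and Fargues \cite{FGL}, applied to a generalized Jacobian.
\end{remark}

\begin{remark}
We do not know whether the hypothesis $p\geq4\ell+7$ can be removed from Theorem \ref{theoremmain}. Condition \ref{M2} cannot be removed. Without it, the constant deformation would qualify whenever the Bertin obstruction vanishes, and that obstruction is insufficient already for $(\Z/p)^2$ \cite{Pag}.
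\end{remark}

\subsection{Outline}
Section \ref{secdisc} bounds the obstruction group of a lift. Section \ref{secapprox} studies the tree of a marked deformation and turns the deformation into an approximate lift. Section \ref{seccyclic} treats cyclic groups and gives examples. Section \ref{secproof} proves the theorems by induction on the group, using Section \ref{secdisc} to recover the precision lost at each step.

\subsection{Notations and conventions}
From now on, $R$ is the ring of integers of a finite extension $K$ of $\operatorname{Frac}W(k)$ containing $\zeta_p$. It has maximal ideal $\m$ and uniformizer $\pi$. We put
\[
\lambda=\zeta_p-1,\qquad \eps=v(\lambda)=\frac1{p-1},\qquad B=R[[z]].
\]
Precisions are positive elements of $v(K^\times)\cup\{\infty\}$, with $\m_\infty=0$. We use two standard facts for $a>\eps$. Roots of unity that are congruent modulo $\m_a$ are equal. The $n$-th power map is a bijection $1+\m_a\to1+\m_{a+v(n)}$.

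\section{Actions on the disc}\label{secdisc}

\subsection{Automorphisms fixing a finite set}
For a finite nonempty set $\Sigma\subset\m$, put
\[
F_\Sigma=\prod_{b\in\Sigma}(z-b),\qquad \Theta_\Sigma=F_\Sigma B\,\partial_z,\qquad U_a(\Sigma)=\{z+F_\Sigma u:u\in\m_aB\}.
\]
The group $U_a(\Sigma)$ consists of the automorphisms that fix $\Sigma$ pointwise and are trivial modulo $\m_a$. It is complete, and it is normalized by every automorphism permuting $\Sigma$. Two such automorphisms differ by an element of $U_a(\Sigma)$ exactly when they agree on $\Sigma$ and modulo $\m_a$.

For $\varphi\in U_a(\Sigma)$, put $\xi(\varphi)=(\varphi(z)-z)\partial_z\in\m_a\Theta_\Sigma$. If $\psi\in U_a(\Sigma)$ and $s$ permutes $\Sigma$, Taylor expansion gives
\begin{equation}\label{eqlinear}
\xi(\varphi\psi)\equiv\xi(\varphi)+\xi(\psi),\qquad \xi(s\varphi s^{-1})\equiv s_*\xi(\varphi)\pmod{\m_{2a}\Theta_\Sigma}.
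\end{equation}
For $\varphi=z+F_\Sigma u$ and $b\in\Sigma$, we also have
\begin{equation}\label{eqderivative}
\varphi'(b)=1+F_\Sigma'(b)u(b).
\end{equation}

\subsection{Quotients}\label{secquotient}
For the rest of this section, a finite $p$-group $H$ acts through a lift of a local action. We fix an $H$-stable set $\Sigma$ as above with $|\Sigma^h|=i(h)$ for all $h\neq1$. Then $h(z)-z$ is a unit times $F_{\Sigma^h}$.

Put $x=\prod_{h\in H}h(z)$. By Weierstrass preparation, $B$ is free of rank $|H|$ over $R[[x]]$. Hence $B^H=R[[x]]$, and likewise $k[[z]]^H=k[[\bar x]]$. Moreover, $x(z)-x(w)$ is a unit times $\prod_h(z-h(w))$. So $\Sigma_1=x(\Sigma)$ is identified with $\Sigma/H$, and $x'(z)$ is a unit times $\prod_{h\neq1}(z-h(z))$. Writing $\sim$ for equality up to a unit of $B$, we obtain
\begin{equation}\label{eqhurwitz}
x'(z)F_\Sigma(z)\sim\prod_{b\in\Sigma}(z-b)^{|H_b|}\sim F_{\Sigma_1}(x).
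\end{equation}
Comparing leading coefficients at $b$ gives
\begin{equation}\label{eqconductor}
v\bigl(F'_{\Sigma_1}(x(b))\bigr)=v(|H_b|)+v(F'_\Sigma(b)).
\end{equation}
By \eqref{eqhurwitz}, the invariant vector field $\theta=F_{\Sigma_1}(x)\partial_x$ generates $\Theta_\Sigma$. Thus $\Theta_\Sigma\cong B$ as $H$-modules. We write $\ev_b(f\theta)=f(b)$.

\begin{lemma}\label{lemlift}
Let $a>\eps$ and $\delta\in U_a(\Sigma_1)$. There is a unique $\tilde\delta\in U_a(\Sigma)$ with $x\circ\tilde\delta=\delta\circ x$. It commutes with $H$.
\end{lemma}

\begin{proof}
By \eqref{eqhurwitz}, we have $x'(z+F_\Sigma w)/x'(z)\in1+wB[[w]]$. Integrating in $w$ gives
\[
\frac{x(z+F_\Sigma w)-x(z)}{x'(z)F_\Sigma}=w+\sum_{j\geq2}\frac{c_j}{j}w^j,\qquad c_j\in B.
\]
Since $v(j)\leq(j-1)\eps$ and $a>\eps$, the sum is a contraction of $\m_aB$. The right side therefore defines a bijection of $\m_aB$. By \eqref{eqhurwitz}, the series $(\delta(x)-x)/(x'F_\Sigma)$ lies in $\m_aB$. This proves existence and uniqueness of $\tilde\delta=z+F_\Sigma w$. Uniqueness gives $h\tilde\delta h^{-1}=\tilde\delta$.
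\end{proof}

\subsection{The obstruction group}
Let $C$ be the completion of an algebraic closure of $K$, with ring of integers $\mathcal O_C$. The next estimate is due to Faltings and Fargues; see \cite[Th\'eor\`eme II.1.1]{FGL}. We include a short derivation that also covers $p=2$.

\begin{lemma}\label{lemHT}
Let $\mathcal G$ be a $p$-divisible group over $\mathcal O_C$, with Tate module $T$ and Lie algebra $N$. Put $L=T(-1)\otimes_{\Z_p}\mathcal O_C$. There is a functorial injection $N\to L$, and $\lambda(L\cap N_C)\subseteq N$.
\end{lemma}

\begin{proof}
Cartier duality gives a map $\mathcal G\to\mathcal M=T(-1)\otimes\mu_{p^\infty}$ that is an isomorphism on Tate modules. Let $\iota:N\to L=\Lie\mathcal M$ be its derivative. On rigid generic fibers, the logarithms $\mathcal G^{\rm rig}\to N_C$ and $\mathcal M^{\rm rig}\to L_C$ are \'etale torsors under the same group $T\otimes\mathbb Q_p/\Z_p$. Hence
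\[
\mathcal G^{\rm rig}=\mathcal M^{\rm rig}\times_{L_C}N_C;
\]
see \cite[\S5.2]{SW}. Let $u\in N_C$ satisfy $\iota(u)\in L$. Then $y\mapsto(\exp(y\iota(u)),yu)$ maps the disc $v(y)>\eps$ analytically into the identity component of $\mathcal G^{\rm rig}$, which is an open unit polydisc. Its derivative at $0$ is $u$, so Cauchy's estimate gives $\lambda u\in N$. If $\iota(u)=0$, this applies to every multiple of $u$, and so $u=0$.
\end{proof}

\begin{proposition}\label{propcohomology}
We have $\cohom^1(H,B)=0$. The kernel of the evaluation map
\[
\cohom^2(H,B)\longrightarrow\cohom^2(H,R^\Sigma)=\bigoplus_{b\in\Sigma/H}\cohom^2(H_b,R)
\]
is killed by $\lambda$.
\end{proposition}

\begin{proof}
The map $B^H\to(B/\pi)^H$ is surjective, so $\cohom^1(H,B)$ has no $\pi$-torsion. It is killed by $|H|$, so it vanishes.

\smallskip\noindent\emph{Passing to a curve.}
Take the Katz--Gabber $H$-cover of $\mathbb P^1_k$ attached to the local action \cite{Katz}. It is \'etale outside one totally ramified point. By the local--global principle \cite{GM98}, \cite[Th\'eor\`eme 3.3.4]{BM}, it lifts to an $H$-cover $f:Y\to\mathbb P^1_R$, with $Y$ smooth, whose completion at that point is $B$. We regard $\Sigma$ as a set of sections of $Y$.

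For $j>0$, the sheaf $\mathcal H^j(H,f_*\mathcal O_Y)$ is killed by $|H|$ and vanishes where $f$ is \'etale. It is therefore supported at one closed point, with stalk $\cohom^j(H,B)$. Since $\mathcal O_{\mathbb P^1}$ has no higher cohomology,
\[
\cohom^2(H,R\Gamma(Y,\mathcal O_Y))=\cohom^2(H,B).
\]
The complex $[\mathcal O_Y\to\bigoplus_{b\in\Sigma}b_*R]$, placed in degrees $0$ and $1$, has hypercohomology only in degree $1$. Call this module $N$. It is an extension of $\cohom^1(Y,\mathcal O_Y)$ by $R^\Sigma/R$, and there is an exact sequence
\[
\cohom^1(H,N)\longrightarrow\cohom^2(H,B)\longrightarrow\cohom^2(H,R^\Sigma).
\]
It suffices to show that $\lambda$ kills $\cohom^1(H,N)$.

\smallskip\noindent\emph{The generalized Jacobian.}
Let $\mathcal J$ classify line bundles of degree zero on $Y$ with a trivialization along each section in $\Sigma$. This is an extension of the Jacobian of $Y$ by the torus $\mathbb G_m^\Sigma/\mathbb G_m$, and $\Lie\mathcal J=N$ equivariantly. Its generic fiber is the generalized Jacobian with modulus $\Sigma$. Thus its Tate module is $T=\cohom_1(Y_C\setminus\Sigma,\Z_p)$.

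Put $n=|\Sigma/H|$. The curve $Y_C\setminus\Sigma$ is a connected \'etale $H$-cover of the line minus $n$ points. Comparison with a cover of a bouquet of $n-1$ circles gives an exact sequence
\[
0\longrightarrow T\longrightarrow\Z_p[H]^{n-1}\longrightarrow\Z_p[H]\longrightarrow\Z_p\longrightarrow0.
\]
Hence $\cohom^1(H,T)=\widehat{\cohom}{}^{-1}(H,\Z_p)=0$, and $T^H$ has rank $n-1$.

Apply Lemma \ref{lemHT} to $\mathcal J[p^\infty]$, and put $N'=L\cap N_C$. Since $\cohom^1(Y_C,\mathcal O)^H=0$, the space $N_C^H$ also has dimension $n-1$. The torsion-free module $L/N'$ therefore has no invariants. It follows that $\cohom^1(H,N')$ injects into $\cohom^1(H,L)=0$. Multiplication by $\lambda$ on $N\otimes_R\mathcal O_C$ factors through $N'$, so it kills $\cohom^1(H,N)\otimes_R\mathcal O_C$. We conclude by faithful flatness.
\end{proof}

\section{Approximate lifts and marked deformations}\label{secapprox}

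\subsection{Approximate lifts}
We allow a small error in the multipliers of Theorem \ref{theoremrealization}.

\begin{definition}\label{defapprox}
An \emph{approximate lift of precision $c$} consists of a finite nonempty set $\Sigma\subset\m$ with an action of $G$, and a map $\rho:G\to\A(R)$ reducing to $\bar\rho$, such that:
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item\label{A1} $\rho(\sigma)$ induces $\sigma$ on $\Sigma$, and $|\Sigma^\sigma|=i(\sigma)$ for $1\neq\sigma\in P$;
\item\label{A2} $\rho(\sigma)\rho(\tau)\equiv\rho(\sigma\tau)\pmod{\m_c}$ for all $\sigma,\tau\in G$;
\item\label{A3} for $b\in\Sigma$ and $\sigma\in P_b$, there is a root of unity $\chi_b(\sigma)\in R$ with
\[
v\bigl(\rho(\sigma)'(b)-\chi_b(\sigma)\bigr)\geq c+v(F_\Sigma'(b)).
\]
\end{enumerate}
It is \emph{exact} if $c=\infty$, that is, if $\rho$ is a homomorphism satisfying \ref{A1}.
\end{definition}

These conditions pass to subgroups. Whenever we compare two approximate lifts, they have the same set $\Sigma$ with the same action.

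\subsection{The tree of a marked deformation}\label{sectree}
Fix a marked deformation over $S=R/\m_c$, with $c>2\eps$ and with multipliers in the roots of unity of $R$. Discard the points $b$ with $P_b=1$. Let $\chi_b:P_b\to R^\times$ be the faithful character given by \ref{M2}.

For $b\neq b'$, put $d(b,b')=v(z_b-z_{b'})$, where $v(0)=c$ in $S$. Put $d(b,b)=\infty$. The function $d$ is $G$-invariant. Differentiating \ref{M1} at $z_b$ gives
\begin{equation}\label{eqfixed}
\sum_{b'\in\Sigma^\sigma\setminus\{b\}}d(b,b')=v(\chi_b(\sigma)-1)\leq\eps\qquad(1\neq\sigma\in P_b).
\end{equation}

\begin{lemma}\label{lemseparation}
We have $d(b,b')\leq\eps$ for all $b\neq b'$.
\end{lemma}

\begin{proof}
Choose $b\neq b'$ with $d(b,b')$ maximal, and suppose it exceeds $\eps$. Let $\tau\in P_b$ have order $p$. By \eqref{eqfixed}, $\tau b'\neq b'$. Evaluating \ref{M1} for $\tau$ at $z_{b'}$ gives $d(\tau b',b')=\min(c,d(b,b')+\eps)$. Maximality forces $z_b=z_{b'}$.

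Let $Q\subseteq P$ be the stabilizer of the element $z_b\in S$, and let $1\neq\sigma\in Q$. Choose $b^*\in\Sigma^\sigma$ with $d(b,b^*)$ maximal. By \eqref{eqfixed}, the other factors in \ref{M1} have total valuation at most $\eps$ at $z_b$. Hence $d(b,b^*)\geq c-\eps$, and $\rho(\sigma)'(z_b)\equiv\chi_{b^*}(\sigma)$ modulo $\m_{c-\eps}$. Since $c-\eps>\eps$, the derivative at $z_b$ embeds $Q$ in the roots of unity. So $Q$ is cyclic. It contains $\tau$ and $P_{b'}\neq1$, and therefore $\tau\in P_{b'}$, a contradiction.
\end{proof}

Evaluating \ref{M1} at $z_b$ now gives
\begin{equation}\label{eqmoved}
d(\sigma b,b)=\sum_{b'\in\Sigma^\sigma}d(b,b')\qquad(\sigma\in P\setminus P_b).
\end{equation}
The precision lost in interpolating on $\Sigma$ is measured by
\[
\kappa=\max_b\kappa_b,\qquad\kappa_b=\sum_{b'\neq b}d(b,b').
\]
The next bound is independent of the number of marked points.

\begin{proposition}\label{propkappa}
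If $p$ is odd, then $\kappa\leq\dfrac{7\ell}{2(p-2)}$.
\end{proposition}

\begin{proof}
Every point of $\Sigma$ has nontrivial stabilizer in $\Omega$. Fix $b$, and for $r\geq0$ put
\[
\Sigma_r=\{b':d(b,b')>r\},\qquad D_r=\{\sigma\in\Omega:\sigma b\in\Sigma_r\}.
\]
The group $D_r$ acts on $\Sigma_r$ and contains $\Omega_{b'}$ for each $b'\in\Sigma_r$. The number $o_r$ of its orbits is nonincreasing in $r$. We have
\begin{equation}\label{eqcount}
\kappa_b=\int_0^\infty(|\Sigma_r|-1)\,dr,\qquad |\Sigma_r|\leq o_r|D_r|/p.
\end{equation}

\smallskip\noindent\emph{Step 1: a Riemann--Hurwitz formula.}
For $1\neq\sigma\in\Omega$, consider the concave function
\[
f_\sigma(r)=\sum_{b'\in\Sigma^\sigma}\min(r,d(b,b'))-r.
\]
It vanishes at $0$, with initial slope $i(\sigma)-1>0$. If $\sigma\in\Omega_b$, it is eventually equal to $v(\chi_b(\sigma)-1)$, by \eqref{eqfixed}. Otherwise it changes sign at $d(\sigma b,b)$, by \eqref{eqmoved}. Put $j_\sigma=\max(f_\sigma,0)$. For $r>0$, we have $j_\sigma(r)>0$ exactly when $\sigma\in D_r$. The right derivative of $j_\sigma$ is $|\Sigma_r^\sigma|-1$ in that case, and $0$ otherwise.

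By Burnside's lemma, $\sum_{\sigma\neq1}j_\sigma$ has right derivative $(o_r-1)|D_r|-(|\Sigma_r|-1)$. Its eventual value is $v(|\Omega_b|)$. This is at most $\ell$, since $\Omega_b$ is cyclic. Hence
\begin{equation}\label{eqRH}
\int_0^\infty(o_r-1)|D_r|\,dr\leq\kappa_b+\ell.
\end{equation}

\smallskip\noindent\emph{Step 2: quotients of order $p$.}
Let $Q\subseteq\Omega$ be a subgroup, and let $H\subset Q$ have index $p$. We claim that
\begin{equation}\label{eqdepthbound}
\Delta_b(r):=\sum_{\sigma\in Q\setminus H}j_\sigma(r)\leq1.
\end{equation}
First suppose $Q_b\not\subseteq H$, and put $D=Q\cap D_r$. Each point of the orbit $Db$ is fixed by $(1-1/p)|Q_b|$ elements of $D\setminus H$. Thus $\sum_{\sigma\in D\setminus H}|\Sigma_r^\sigma|\geq|D\setminus H|$, and $\Delta_b$ is nondecreasing. Its eventual value is the sum of $v(\chi_b(\sigma)-1)$ over the generators of $Q_b$, which is $1$.

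In general, choose $b^*$ with $Q_{b^*}\not\subseteq H$ and $d(b,b^*)$ maximal. For $r\leq d(b,b^*)$, we have $\Delta_b=\Delta_{b^*}$. For larger $r$, no element of $Q\setminus H$ fixes a point of $\Sigma_r$, so $\Delta_b$ is nonincreasing. This proves \eqref{eqdepthbound}.

\smallskip\noindent\emph{Step 3: the last orbit.}
Let $r_0$ be the least $r$ with $o_r=1$. For $r<r_0$, we have $o_r\leq2(o_r-1)$. By \eqref{eqcount} and \eqref{eqRH}, the interval $[0,r_0)$ contributes at most $2(\kappa_b+\ell)/p$ to $\kappa_b$.

Fix $r'\geq r_0$, put $Q=D_{r'}$, and let $H\supseteq\Omega_b$ have index $p$ in $Q$. All points of $\Sigma_{r'}$ are $Q$-translates of $b$, so their stabilizers lie in $H$. For $r\geq r'$, the function $\Delta_b$ therefore has slope $-(1-1/p)|D_r|$ as long as $D_r\not\subseteq H$. By \eqref{eqdepthbound},
\[
\int_{r'}^{r''}|D_r|\,dr\geq\frac p{p-1}\quad\Longrightarrow\quad D_{r''}\subseteq\Omega_b\operatorname{Frat}(Q).
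\]
Here the right side is the intersection of all such $H$, and $\operatorname{Frat}$ denotes the Frattini subgroup. If $Q\subseteq\Omega_b\Omega^{(i)}$, then $\operatorname{Frat}(Q)\subseteq\Omega_b\Omega^{(i+1)}$. After $\ell$ repetitions, we reach $D_r=\Omega_b$ and $\Sigma_r=\{b\}$. By \eqref{eqcount}, the interval $[r_0,\infty)$ contributes at most $\ell/(p-1)$ to $\kappa_b$.

Altogether, $(p-2)\kappa_b\leq2\ell+p\ell/(p-1)\leq7\ell/2$.
\end{proof}

\subsection{Approximate lifts arise from marked deformations}

\begin{proposition}\label{propinterpolation}
In the setting of \S\ref{sectree}, suppose $c>\kappa+\eps$. Any lifts of the $z_b$ to $R$ form the set $\Sigma$ of an approximate lift of precision $c-\kappa-\eps$.
\end{proposition}

\begin{proof}
The chosen lifts are distinct by Lemma \ref{lemseparation}. Identify them with $\Sigma$ and put $F=F_\Sigma$, so that $v(F'(b))=\kappa_b$. Lift each $\rho(\sigma)$ to a series $\rho_1(\sigma)\in B$. Put $y_b=\sigma b-\rho_1(\sigma)(b)\in\m_c$ and
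\[
\Lambda_\sigma=\sum_{b\in\Sigma}\frac{y_b}{F'(b)}\cdot\frac{F(z)}{z-b}\in\m_{c-\kappa}B.
\]
Then $\rho_1(\sigma)+\Lambda_\sigma$ induces $\sigma$ on $\Sigma$. Reducing \ref{M1} modulo $\m$ gives $|\Sigma^\sigma|=i(\sigma)$, so \ref{A1} holds. The relations hold modulo $\m_{c-\kappa}$. Finally,
\[
\frac{\Lambda_\sigma'(b)}{F'(b)}=\sum_{b'\neq b}\Bigl(\frac{y_b}{F'(b)}+\frac{y_{b'}}{F'(b')}\Bigr)\frac1{b-b'}
\]
has valuation at least $c-\kappa-\eps$, by Lemma \ref{lemseparation}. Together with \ref{M2}, this gives \ref{A3}.
\end{proof}

\subsection{Marking a deformation}
Beyond $p^e$, the marking is automatic.

\begin{proposition}\label{propmarking}
Let $\rho$ be a deformation over $R/\m_c$, with $c>e+2\eps$, and put $c'=c-e-\eps$. After a finite extension of $R$, its reduction modulo $\m_{c'}$ is part of a marked deformation with multipliers in the roots of unity of $R$.
\end{proposition}

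\begin{proof}
Lift each $\rho(\sigma)$ to $\tilde\sigma\in\A(R)$. Enlarge $R$ to contain $\zeta_{p^e}$ and the fixed points of $\tilde\sigma$ for all $\sigma\neq1$. Note that $c>1$ and $c>3\eps$.

For each subgroup $Z\subseteq P$ of order $p$, choose a generator $\tau$, and let $\Sigma_Z$ be the fixed set of $\tilde\tau$. The series $(\tilde\tau^p(z)-z)/(\tilde\tau(z)-z)$ lies in $\m_cB$. At a fixed point with multiplier $\omega$, its value is $\Phi_p(\omega)$. As $c>1$, we get $v(\omega-\zeta)>\eps$ for some primitive $p$-th root of unity $\zeta$. Thus the fixed points are simple, and
\begin{equation}\label{eqorderp}
\sum_{b'\in\Sigma_Z\setminus\{b\}}v(b-b')=\eps\qquad(b\in\Sigma_Z).
\end{equation}
Consequently, a point fixed by $Z$ modulo $\m_a$, with $2\eps<a\leq c$, is congruent modulo $\m_{a-\eps}$ to exactly one point of $\Sigma_Z$.

Let $\Sigma$ be the disjoint union of the $\Sigma_Z$. For $\sigma\in G$ and $b\in\Sigma_Z$, the point $\tilde\sigma(b)$ is congruent modulo $\m_{c-\eps}$ to a unique point $\sigma b\in\Sigma_{\sigma Z\sigma^{-1}}$. By uniqueness, this defines an action of $G$.

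For $\sigma\in P_b$, we have $\tilde\sigma'(b)^{p^e}\equiv1$ modulo $\m_{c-\eps}$. Hence $\tilde\sigma'(b)$ is congruent modulo $\m_{c'}$ to a unique root of unity $\chi_b(\sigma)$, and $\chi_b$ is a character. If $Z'\subseteq P_b$ has order $p$, then $b$ is congruent modulo $\m_{c-2\eps}$ to a point of $\Sigma_{Z'}$. Since $c-2\eps>\eps$, the character $\chi_b$ is nontrivial on $Z'$. This proves \ref{M2}. In particular, $P_b$ is cyclic.

Let $1\neq\sigma\in P$, and let $Z\subseteq\langle\sigma\rangle$ have order $p$. Since stabilizers are cyclic, $\Sigma^\sigma\subseteq\Sigma_Z$. Each root of $f=\tilde\sigma(z)-z$ is congruent modulo $\m_{c-\eps}$ to a unique $b\in\Sigma_Z$, and this $b$ lies in $\Sigma^\sigma$. Two roots, counted with multiplicity, cannot give the same $b$, because $v(f'(b))=v(\chi_b(\sigma)-1)\leq\eps$. Every $b\in\Sigma^\sigma$ occurs, because otherwise \eqref{eqorderp} would give $v(f(b))\leq\eps<c-\eps$. This proves \ref{M1}.
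\end{proof}

\section{The cyclic case and examples}\label{seccyclic}

For cyclic groups, realization reduces entirely to interpolation.

\begin{proposition}\label{propcyclic}
Let $\alpha\in\A(R)$ permute a finite nonempty set $\Sigma\subset\m$, and let its reduction $\bar\alpha$ have order $p^n$. Suppose that $\alpha^{p^n}\in U_a(\Sigma)$ for some $a>0$, and that $|\Sigma^{\alpha^j}|=i(\bar\alpha^j)$ for $0<j<p^n$. Let $\nu_b$ be the order of the stabilizer of $b$ in $\Z/p^n$, and put $\Sigma^*=\{b:\nu_b>1\}$. Suppose that, for each $b\in\Sigma^*$, the multiplier of $\alpha^{p^n/\nu_b}$ at $b$ is a primitive $\nu_b$-th root of unity.

Then there is an automorphism $\alpha^*\equiv\alpha\pmod{\m_a}$ of order $p^n$, with the same values on $\Sigma$ and the same derivatives on $\Sigma^*$.
\end{proposition}

\begin{proof}
Put $w=\alpha^{p^n}$, and suppose $w$ is not the identity. At $b\in\Sigma^*$ we have $w'(b)=1$, so $w(z)-z$ vanishes to some order $j\geq2$. The map $w$ commutes with an automorphism whose multiplier at $b$ is a primitive $\nu_b$-th root of unity $\zeta$. Comparing terms of order $j$ gives $\zeta^{j-1}=1$. Hence $j\geq\nu_b+1$.

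Choose $\varpi\in R$ of valuation $a$, and let $\eta$ be the reduction of $\varpi^{-1}\xi(w)$. By \eqref{eqlinear}, this vector field is $\bar\alpha$-invariant. We have just shown that
\[
\ord_z\eta\geq|\Sigma|+\sum_{b\in\Sigma^*}\nu_b.
\]
The different of $k[[z]]$ over its ring of invariants has exponent
\[
\sum_{0<j<p^n}i(\bar\alpha^j)=\sum_{b\in\Sigma^*}(\nu_b-1).
\]
Choose $f$ of trace $1$ in the inverse different. Then $\ord_z(f\eta)\geq|\Sigma|+|\Sigma^*|$ and $\sum_{j=0}^{p^n-1}\bar\alpha^j_*(f\eta)=\eta$. So there is $\varphi\in z+\varpi F_\Sigma F_{\Sigma^*}B$ such that $\varpi^{-1}\xi(\varphi)$ reduces to $-f\eta$. By \eqref{eqlinear},
\[
(\varphi\alpha)^{p^n}=\varphi\,(\alpha\varphi\alpha^{-1})\cdots(\alpha^{p^n-1}\varphi\alpha^{1-p^n})\,w\in U_{a+v(\pi)}(\Sigma).
\]
Replacing $\alpha$ by $\varphi\alpha$ preserves its values on $\Sigma$ and its derivatives on $\Sigma^*$. Iterating gives a sequence that converges to $\alpha^*$.
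\end{proof}

\begin{example}
Let $\bar\alpha$ have order $p$, with $i(\bar\alpha)=h+1$. Take distinct points $b_0,\ldots,b_h\in\m$ and primitive $p$-th roots of unity $\omega_0,\ldots,\omega_h$. These are the fixed points and multipliers of a lift of order $p$ if and only if, for $0\leq j\leq h$,
\[
\sum_{i=0}^h\frac{b_i^j}{\omega_i-1}\quad\text{is integral and reduces to}\quad\Res_{z=0}\frac{z^j\,dz}{\bar\alpha(z)-z}.
\]
Indeed, put $F=\prod_i(z-b_i)$. By Proposition \ref{propcyclic}, we need only a unit $u\in B$ reducing to $z^{h+1}/(\bar\alpha(z)-z)$, with $u(b_i)=F'(b_i)/(\omega_i-1)$; we then take $\alpha=z+F/u$. Expanding the Lagrange interpolation formula at infinity gives the stated conditions.
\end{example}

\begin{example}
Let $p\nmid h$, and put
\[
q=(1+t^h)^{1/h},\qquad\alpha(z)=qz(1+z^h)^{-1/h}\in\A(k[[t]]).
\]
This automorphism has infinite order, and $\alpha^p(z)=q^pz(1+\Phi_p(q^h)z^h)^{-1/h}$. So it has order $p$ modulo $\Phi_p(q)$. Its fixed points are $0$, with multiplier $q$, and the roots of $z^h=t^h$, with multiplier $q^{-h}$. For odd $p$, this is a marked deformation as in Theorem \ref{theoremmain}(b). It is the reduction modulo $p$ of the classical lift of an Artin--Schreier action \cite{SOS,GM98}.
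\end{example}

\section{Proof of the lifting theorems}\label{secproof}

\subsection{Recovering precision}
Once an approximate lift is moderately close to an exact one, it is close to an exact one at almost its full precision.

\begin{lemma}\label{lemrecover}
Let $H$ be a $p$-group, and let $\rho$ be an approximate lift of a local $H$-action, of precision $c\leq\infty$. Let $\rho_0$ be an exact lift with $\rho_0\equiv\rho\pmod{\m_a}$, where $a>\eps$. Then there is $\varphi\in U_a(\Sigma)$ with
\[
\varphi\rho_0\varphi^{-1}\equiv\rho\pmod{\m_{c-\eps}}.
\]
\end{lemma}

\begin{proof}
We may assume $a<c-\eps$. Put $a'=\min(c,2a)$, so that $a'-\eps>a$. Choose $\varpi$ of valuation $a'$, and let $H$ act on $\Theta_\Sigma$ through $\rho_0$.

Write $\rho(\sigma)=\varphi_\sigma\rho_0(\sigma)$, with $\varphi_\sigma\in U_a(\Sigma)$, and put $\xi_\sigma=\xi(\varphi_\sigma)$. By \ref{A2} and \eqref{eqlinear},
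\[
(\partial\xi)(\sigma,\tau)=\xi_\sigma+\sigma\xi_\tau-\xi_{\sigma\tau}\in\varpi\Theta_\Sigma.
\]
Thus $\varpi^{-1}\partial\xi$ is a $2$-cocycle with values in $\Theta_\Sigma\cong B$.

Let $\sigma\in H_b$. The multiplier $\rho_0(\sigma)'(b)$ is a root of unity congruent to $\chi_b(\sigma)$ modulo $\m_a$, so the two are equal. By \ref{A3} and \eqref{eqderivative}, $\ev_b(\xi_\sigma)\in\m_c$. The image of our cocycle in $\cohom^2(H_b,R)$ is therefore the coboundary of the integral cochain $\varpi^{-1}\ev_b(\xi)$.

By Proposition \ref{propcohomology}, we have $\lambda\varpi^{-1}\partial\xi=\partial\xi'$ for a cochain $\xi'$ with values in $\Theta_\Sigma$. Then $\xi-\varpi\lambda^{-1}\xi'$ is a $1$-cocycle with values in $\m_a\Theta_\Sigma\cong B$. By the same proposition, it has the form $\sigma\mapsto u-\sigma u$, with $u\in\m_a\Theta_\Sigma$. Choose $\varphi\in U_a(\Sigma)$ with $\xi(\varphi)=u$. By \eqref{eqlinear},
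\[
\varphi\rho_0\varphi^{-1}\equiv\rho\pmod{\m_{a'-\eps}}.
\]
Each repetition either reaches $c-\eps$ or doubles $a-\eps$. For finite $c$, the process terminates. For $c=\infty$, the product of the conjugating elements converges.
\end{proof}

\subsection{Construction of the lift}

\begin{theorem}\label{theoremapprox}
Every approximate lift $\rho$ of precision $c>3\eps$ is congruent modulo $\m_{c-\eps}$ to an exact lift.
\end{theorem}

\begin{proof}
Put $a=c-\eps>2\eps$. We first treat $G=P$, by induction on $|P|$; the trivial group is immediate. Choose $H\subset P$ of index $p$ and $g\in P\setminus H$. By induction, there is an exact lift $\rho_H\equiv\rho|_H\pmod{\m_a}$. We use the notation $x$ and $\Sigma_1$ of \S\ref{secquotient} for $\rho_H$.

\smallskip\noindent\emph{Step 1: normalizing $H$.}
The map $h\mapsto\rho(g)\rho_H(g^{-1}hg)\rho(g)^{-1}$ is an exact lift congruent to $\rho_H$ modulo $\m_a$. By Lemma \ref{lemrecover} with infinite precision, it equals $\varphi\rho_H\varphi^{-1}$ for some $\varphi\in U_a(\Sigma)$. Then $s=\varphi^{-1}\rho(g)$ satisfies
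\begin{equation}\label{eqnormalize}
s\rho_H(h)s^{-1}=\rho_H(ghg^{-1}),\qquad s^p\rho_H(g^p)^{-1}\in U_a(\Sigma).
\end{equation}
So $s$ descends to an automorphism $\alpha$ of the quotient disc, with $x\circ s=\alpha\circ x$. It permutes $\Sigma_1$, and $\alpha^p\in U_a(\Sigma_1)$. Its reduction generates the action of $P/H$.

For $0<j<p$, the quotient formula \cite[IV, Proposition 3]{Serre} and orbit counting give
\[
i(\bar\alpha^j)=\frac1{|H|}\sum_{\sigma\in g^jH}i(\sigma)=\frac1{|H|}\sum_{\sigma\in g^jH}|\Sigma^\sigma|=|\Sigma_1^{\alpha^j}|.
\]
In particular, $\alpha(x)-x$ is a unit times $F_E(x)$, where $E=\Sigma_1^\alpha$.

\smallskip\noindent\emph{Step 2: multipliers on the quotient.}
Let $y=x(b)\in E$, and choose $\sigma=gh\in P_b$ with $h\in H$. The automorphism $s\rho_H(h)$ differs from $\rho(\sigma)$ by an element of $U_a(\Sigma)$. By \ref{A3} and \eqref{eqderivative}, its multiplier $\omega$ at $b$ satisfies
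\[
v(\omega-\chi_b(\sigma))\geq a+v(F_\Sigma'(b)).
\]
The map $x$ has ramification index $|H_b|$ at $b$, so $\alpha'(y)=\omega^{|H_b|}$. Put $\zeta_y=\chi_b(\sigma)^{|H_b|}$. Since $a>\eps$, equation \eqref{eqconductor} gives
\begin{equation}\label{eqmultiplier}
v(\alpha'(y)-\zeta_y)\geq a+v(F_{\Sigma_1}'(y)).
\end{equation}
As $\alpha^p\in U_a(\Sigma_1)$, we have $\zeta_y^p=1$. Moreover,
\[
v(\alpha'(y)-1)=v(F_E'(y))\leq v(F'_{\Sigma_1}(y)).
\]
Comparing with \eqref{eqmultiplier} shows that $\zeta_y\neq1$ and $v(F_E'(y))=\eps$.

\smallskip\noindent\emph{Step 3: correcting the quotient.}
By \eqref{eqmultiplier} and Lagrange interpolation on $E$, there is $u\in\m_{a-\eps}R[x]$ with
\[
1+F'_{\Sigma_1}(y)u(y)=\zeta_y/\alpha'(y)\qquad(y\in E).
\]
The automorphism $(x+F_{\Sigma_1}u)\circ\alpha$ has multiplier $\zeta_y$ at each $y\in E$, and its $p$-th iterate lies in $U_{a-\eps}(\Sigma_1)$. Proposition \ref{propcyclic} now gives $\delta\in U_{a-\eps}(\Sigma_1)$ such that $\delta\alpha$ has order $p$.

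\smallskip\noindent\emph{Step 4: returning to the disc.}
Since $a-\eps>\eps$, Lemma \ref{lemlift} lifts $\delta$ to $\tilde\delta\in U_{a-\eps}(\Sigma)$, commuting with $H$. The element $s^*=\tilde\delta s$ satisfies the first relation in \eqref{eqnormalize}. The automorphism $(s^*)^p\rho_H(g^p)^{-1}$ lies in $U_{a-\eps}(\Sigma)$ and preserves $x$. It is trivial by the uniqueness in Lemma \ref{lemlift}.

Thus $s^*$ and $\rho_H$ define an exact lift of $P$, congruent to $\rho$ modulo $\m_{a-\eps}$. By Lemma \ref{lemrecover}, a conjugate of it is congruent to $\rho$ modulo $\m_{c-\eps}$. This completes the induction.

\smallskip\noindent\emph{The tame part.}
Let $G=P\rtimes\langle g\rangle$, with $g$ of order $m$, and let $\rho_P$ be the exact lift just constructed. The argument of Step 1 gives $s\in U_a(\Sigma)\rho(g)$ that normalizes $\rho_P$ as $g$ does. Then $w=s^m$ lies in $U_a(\Sigma)$ and commutes with $s$ and $\rho_P(P)$. By \eqref{eqlinear}, $w^{p^n}$ tends to the identity, so $w^y$ is defined for $y\in\Z_p$. The element $sw^{-1/m}$ has order $m$ and extends $\rho_P$ to the required lift of $G$.
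\end{proof}

\subsection{Deduction of the criteria}

\begin{proof}[Proof of Theorem \ref{theoremrealization}]
The data form an approximate lift of precision $c$, so Theorem \ref{theoremapprox} applies. The old and new multipliers are roots of unity congruent modulo $\m_{c-\eps}$, and hence are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremtruncated}]
Proposition \ref{propkappa} gives $c>\kappa+4\eps$. Proposition \ref{propinterpolation} then gives an approximate lift of precision greater than $3\eps$, and Theorem \ref{theoremapprox} applies.
\end{proof}

\begin{remark}
The wild ramification points of this lift are arbitrarily prescribed lifts of the $z_b$. Their distances, stabilizers and multipliers are those of the marked deformation. For a $p$-group, these data determine the Hurwitz tree of \cite{BW}. So a Hurwitz tree is realized by a lift of $\bar\rho$ exactly when it is realized by a marked deformation as in Theorem \ref{theoremtruncated}.
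\end{remark}

\begin{proof}[Proof of Theorem \ref{theoremmain}]
The hypothesis gives $(4\ell+4)/(p-2)<1-\eps$. Clearly (a) implies (c). Given (c), adjoin $\zeta_p$ to $R$. Proposition \ref{propmarking} produces a marked deformation modulo $\m_{1-\eps}$, and Theorem \ref{theoremtruncated} gives (a).

Put $n=p^{e-1}(p-1)$, so that $\Phi_{p^e}(q)=(q-1)^n$ in characteristic $p$. Assume (a), and enlarge $R$ to contain $\zeta_{p^e}$ and the fixed points of all nontrivial elements of $P$. In characteristic zero, a finite stabilizer acts faithfully on the tangent line. These points therefore mark the lift. We have $R/p\cong k[[t]]/(t^N)$, where $N=1/v(\pi)$. If $q\in k[[t]]$ represents $\zeta_{p^e}$, then $\ord_t(q-1)=N/n$. Hence $R/p\cong k[[t]]/(\Phi_{p^e}(q))$, and (b) follows.

Assume (b). We lift the base ring as in Deligne's theory of truncated valuation rings \cite{Del}. Put $u=q-1$. The ring $k[[t]]$ is obtained from $k[[u]]$ by adjoining a root of an Eisenstein polynomial. Reduce this polynomial modulo $u^n$, and lift it to a monic polynomial over $W(k)[\zeta_{p^e}]$, using
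\[
W(k)[\zeta_{p^e}]/p\cong k[[u]]/(u^n),\qquad\zeta_{p^e}\longmapsto1+u.
\]
Since $n\geq2$, the lift is Eisenstein. It defines a finite extension $R$ with $R/p\cong k[[t]]/(\Phi_{p^e}(q))$, where $\zeta_{p^e}$ corresponds to $q$. Theorem \ref{theoremtruncated} with $c=1$ gives (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corglobal}]
By the local--global principle, it suffices to check that $p\geq4\ell+7$ for each wild inertia group $P$. If $P$ is abelian, then $\ell=1$. If $g\geq2$, Stichtenoth's bound \cite{Sti} gives
\[
|P|\leq\max\Bigl(\frac{pg}{p-1},\frac{4pg^2}{(p-1)^2}\Bigr)\leq g^2.
\]
Thus $\ell\leq\log_p|P|\leq2\log_pg\leq(p-7)/4$.
\end{proof}

\end{document}
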